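\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath, amssymb, amsthm, enumitem}
\usepackage[colorlinks, citecolor=blue, linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
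\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\CM}{\overline{\mathcal{M}}}
\newcommand{\delbar}{\overline{\partial}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Kur}{\mathrm{Kur}}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\pre}{\mathrm{pre}}
\newcommand{\ssc}{\mathrm{sc}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\newcommand{\step}[2]{\par\medskip\noindent\textbf{Step #1:} \emph{#2}\par\smallskip}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ob}{Ob}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\eu}{eu}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\GW}{GW}
\DeclareMathOperator{\PD}{PD}

\begin{document}

\title[Uniqueness of the virtual fundamental class]{Uniqueness of the virtual fundamental class \\ and the equality of polyfold, Kuranishi and algebraic Gromov--Witten invariants}
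\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The virtual fundamental class of the moduli space of stable maps has been constructed in several different ways.
We prove that for closed symplectic manifolds there is exactly one such class which is the fundamental class on regular simple curves, is invariant under deformation of the almost complex structure, and is compatible with multiplying the target by a projective space.
The proof uses no gluing theorem. It expresses every Gromov--Witten invariant of $Q$ as an integral over a manifold of simple curves in $Q\times\PP^N$.

We deduce that, in every genus and for every closed symplectic manifold, the polyfold class of Hofer, Wysocki, and Zehnder equals the class of a global Kuranishi chart of the kind built by Abouzaid, McLean, and Smith. For projective manifolds we prove that both equal the algebraic class of Behrend and Fantechi.
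\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{The uniqueness problem}

In the 1990s, Gromov--Witten invariants were defined for all closed symplectic manifolds \cite{FO,LT1,Sie1} and for all smooth projective varieties \cite{Beh1,BF}.
Later constructions use polyfolds \cite{HWZGW}, implicit atlases \cite{Par}, and global Kuranishi charts \cite{AMS1,AMS2,HS}.
Each of them attaches a homology class to the same compact space of stable maps, and this raises a question:
\textit{Is the virtual fundamental class independent of the method used to construct it?}

Li and Tian \cite{LT2} and Siebert \cite{Sie2} compared their own symplectic constructions with the algebraic one.
For polyfolds, Schmaltz rewrote the invariants as intersection numbers \cite{Sch1} and then used this description to prove the following.

\begin{theorem}[\cite{Sch3}]
The genus zero polyfold Gromov--Witten invariants of a semipositive symplectic manifold agree with those defined by pseudocycles.
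\end{theorem}

Also in the semipositive case, Hirschi \cite{Hir} compared the charts of \cite{HS} with the invariants of Ruan and Tian \cite{RT}.
Ways of extracting Kuranishi data from a polyfold are studied in \cite{Yang,MW}.
Ionel and Parker \cite{IP1} proposed characterizing the virtual class by naturality conditions, and described a program for doing so with stabilizing divisors.

We characterize the virtual class by three axioms.
Let $(Q,\omega)$ be a closed symplectic manifold of dimension $2n>0$ with a compatible almost complex structure $J$.
Let $\CM=\CM_{A,g,k}(Q,J)$ be the compact space of stable $J$-holomorphic maps of genus $g$ with $k$ marked points in the class $A\in H_2(Q;\Z)$. Its virtual dimension is
\[
d=2c_1(A)+(2n-6)(1-g)+2k.
\]
We call a stable map $u$ \textbf{simple} if each component of its domain contains a smooth point $z$ with $du(z)\neq0$ and $u^{-1}(u(z))=\{z\}$.
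The simple maps with smooth domain which are Fredholm regular (the domain being allowed to vary) form an open subset $\cM^*\subset\CM$. It is an oriented $d$-manifold, and it may be empty.

Fix integers $m,N\geq1$. For a nodal curve $C$ of genus $g$, let $\Emb(C)$ be the set of holomorphic embeddings $\iota:C\to\PP^N$ of degree $m$ with $H^1(C,\iota^*\cO(1))=0$. By the Euler sequence $H^1(C,\iota^*T\PP^N)=0$, so $\Emb(C)$ is a complex manifold of dimension $r=(N+1)m+N(1-g)$.
Consider
\[
U\ \subset\ \CM':=\CM_{(A,m),g,k}(Q\times\PP^N,J\times i),
\]
the open subset of maps $(u,\iota)$ for which $u$ is stable and $\iota\in\Emb(C)$.
Let $p:U\to\CM$ forget $\iota$.
We call $\tau\in H^{2r}_c(U)$ a \textbf{Thom class} if $\int_{\Emb(C)}\tau=1$ for every stable map $(C,u)$ in $\CM$.
Here and below, cohomology is \v{C}ech cohomology with real coefficients.

\begin{definition}\label{def:axioms}
A \textbf{system of virtual classes} assigns to all $(Q,\omega,J,A,g,k)$ a linear functional $[\CM]$ on $H^d(\CM)$, subject to the following axioms.
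\begin{itemize}
\item \textbf{(normalization).} If $\alpha\in H^d_c(\cM^*)$, then $\pair{\alpha}{[\CM]}=\int_{\cM^*}\alpha$.
\item \textbf{(deformation).} If $J_t$, $t\in[0,1]$, is a smooth path of compatible almost complex structures and $\alpha$ is a class of degree $d$ on the parametrized moduli space $\bigcup_t\{t\}\times\CM(J_t)$, then $\pair{\alpha}{[\CM(J_0)]}=\pair{\alpha}{[\CM(J_1)]}$.
\item \textbf{(stabilization).} If $\tau$ is a Thom class and $\alpha\in H^d(\CM)$, then
\[
\pair{\tau\cup p^*\alpha}{[\CM']}=\pair{\alpha}{[\CM]}.
\]
\end{itemize}
\end{definition}

The last axiom says that an unobstructed map to $\PP^N$ adds nothing to the obstruction theory. It is a weak, local relative of the product formula \cite{Beh2}.

\begin{theorem}[Uniqueness of the virtual fundamental class]\label{thm:unique}
There exists exactly one system of virtual classes. We denote it by $[\CM]^{\vir}$. It takes rational values on rational cohomology classes.
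\end{theorem}

The class has a description which involves no abstract perturbations, branches, weights, or isotropy groups.

\begin{theorem}[The virtual class as a count of simple curves]\label{thm:count}
For suitable $m$ and $N$ there exists a Thom class $\tau$.
Let $\alpha\in H^d(\CM)$, and let $J'$ be a generic compatible almost complex structure on $Q\times\PP^N$ sufficiently close to $J\times i$.
Then $\tau\cup p^*\alpha$ determines, by continuation from $J\times i$ to $J'$, a compactly supported class $\gamma_{J'}$ of top degree on the manifold $\cM^*_{(A,m),g,k}(Q\times\PP^N,J')$, and
\[
\pair{\alpha}{[\CM]^{\vir}}=\int_{\cM^*_{(A,m),g,k}(Q\times\PP^N,J')}\gamma_{J'}.
\]
\end{theorem}

All curves in $U$ are embedded, so classical transversality applies near $U$. The difficulty is that $U$ is not compact, and the main point is the existence of $\tau$, which confines the problem to a compact part of $U$.
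We obtain $\tau$ by letting $N$ grow. After the Jacobian of $C$ is unwrapped, the relevant part of $\Emb(C)$ approximates $\CC P^\infty$, and the obstructions to $\tau$ move above the dimension of $\CM$.

Several ingredients come from earlier work.
The line bundle with which we embed the domains goes back to Siebert \cite{Sie1}, and projective embeddings of the domains are the basis of \cite{AMS1,AMS2,HS}.
Letting $N$ grow is modeled on the approximations of classifying spaces in equivariant intersection theory \cite{EG}.
We use the perturbations of \cite{RT}, and we use the continuity of \v{C}ech theory as Ionel and Parker do \cite{IP1,IP2}.
Cieliebak and Mohnke \cite{CM} gave an earlier construction by classical transversality in genus zero, using Donaldson divisors.

Theorems~\ref{thm:unique} and \ref{thm:count} are proved in \S~\ref{sec:unique}.
The topological tools are collected in \S~\ref{subsec:topology}.
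In \S~\ref{subsec:thom} we construct Thom classes, and in \S~\ref{subsec:transversality} we count perturbed curves over a fixed family of domains.
The two are combined in \S~\ref{subsec:solving}.

\subsection{Polyfold, Kuranishi and algebraic classes}

Polyfold theory perturbs $\CM$ to a weighted branched orbifold, and branched integration defines a class $[\CM]^{\poly}$.
A global Kuranishi chart presents $\CM$ as the zero set of a section of a bundle of finite rank, modulo a compact group, and the Euler class defines $[\CM]^{\Kur}$. We consider the \emph{framed} charts of Definition~\ref{def:framed}, which records the features of the construction in \cite[\S~4]{AMS2} that we need.
When $Q$ is projective, the intrinsic normal cone defines a class in a Chow group \cite{Beh1,BF}, whose image in homology we denote by $[\CM]^{\alg}$.

\begin{theorem}[Equality of the virtual classes]\label{thm:compare}
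Let $(Q,\omega)$ be a closed symplectic manifold, and let $A$, $g$, $k$ be arbitrary.
\begin{enumerate}[label=\textup{\Roman*.}, ref=\Roman*]
\item\label{part:poly} $[\CM]^{\poly}=[\CM]^{\vir}$.
\item\label{part:kur} $[\CM]^{\Kur}=[\CM]^{\vir}$ for every framed global Kuranishi chart.
\item\label{part:alg} If $(Q,J)$ is a smooth projective variety, then $[\CM]^{\alg}=[\CM]^{\vir}$.
\end{enumerate}
\end{theorem}

We prove this in \S~\ref{sec:compare}.
In \S~\ref{subsec:polyfold} we verify the three axioms inside polyfold theory.
In \S~\ref{subsec:kuranishi} we turn a global chart into a Thom class.
In \S~\ref{subsec:algebraic} we treat the algebraic class by degenerating the graph of a section to a cone, an idea we take from Siebert \cite{Sie2}.
At no point do the smooth structures of two different theories have to be compared.

\subsection{Application: Computing the polyfold Gromov--Witten invariants}

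Suppose that $2g+k\geq3$. Write $ev_i:\CM\to Q$ for the evaluation maps and $\pi:\CM\to\CM_{g,k}$ for the map to the Deligne--Mumford space.
For $\alpha_i\in H_*(Q;\Q)$ and $\beta\in H_*(\CM_{g,k};\Q)$, let $\GW^Q_{A,g,k}(\alpha_1,\ldots,\alpha_k;\beta)$ be the polyfold invariant. It is defined as a branched integral in \cite[Thm.~1.12]{HWZGW} and, equivalently, as an intersection number in \cite{Sch1}.

\begin{corollary}[Polyfold invariants are the algebraic invariants]\label{cor:gw}
If $Q$ is a smooth projective variety with a K\"ahler form, then
\[
\GW^Q_{A,g,k}(\alpha_1,\ldots,\alpha_k;\beta)
=\int_{[\CM]^{\alg}}ev_1^*\PD(\alpha_1)\cup\cdots\cup ev_k^*\PD(\alpha_k)\cup\pi^*\PD(\beta).
\]
For an arbitrary closed symplectic manifold the same formula holds with $[\CM]^{\Kur}$ in place of $[\CM]^{\alg}$.
\end{corollary}

Thus every computation of algebraic Gromov--Witten invariants is also a computation of polyfold invariants.
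For example, virtual localization \cite{GP} determines the polyfold invariants of all projective toric manifolds, semipositive or not, in all genera.

\begin{remark}
We do not verify the axioms for the constructions of \cite{FO,Par,HS}.
For each of them, Theorem~\ref{thm:unique} reduces the comparison with the three classes above to statements internal to that construction.
\end{remark}

\section{The uniqueness problem for the virtual fundamental class}\label{sec:unique}

This section relies on Gromov compactness, classical transversality, and sheaf cohomology.
Everything in it remains valid with rational coefficients.
Moduli spaces of regular curves carry their usual orientations, obtained by deforming the linearized operator to a complex linear one.

\subsection{Elementary algebraic topology}\label{subsec:topology}

All spaces are Hausdorff. We identify Borel--Moore homology classes of a locally compact space $Y$ with linear functionals on $H^*_c(Y)$.

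\subsubsection*{Continuation}
A map $q:\cY\to\cP$ of metrizable spaces is \textbf{locally proper} if every point of $\cY$ has a neighborhood which is proper over some neighborhood of its image.
The base change theorem \cite{SS} states that the stalk of $R^jq_!\R$ at $x\in\cP$ is $H^j_c(\cY_x)$.
In other words, every $\gamma\in H^j_c(\cY_x)$ extends, over a neighborhood $\cP'$ of $x$, to a class whose support is proper over $\cP'$. Any two such extensions agree after shrinking $\cP'$.
We call the extension, and its restrictions $\gamma_{x'}\in H^j_c(\cY_{x'})$, the \textbf{continuation} of $\gamma$.

\subsubsection*{Fiber integration}
Suppose that $f:Y'\to Y$ is, locally on $Y'$, a projection with fiber $\R^{2r}$, and that the fibers are coherently oriented.
Integration along the fibers, denoted $f_!$, is defined on classes whose support is proper over $Y$ and lowers degree by $2r$ \cite[\S~3.3]{KS}.
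It commutes with base change, and satisfies the projection formula and Fubini's theorem. When $r=0$ it is summation over the fibers.
Since continuations are unique, they commute with fiber integration, cup products, and extension by zero.

\subsubsection*{Thin spaces}
Adapting a term from \cite{IP2}, we call a locally compact separable metrizable space $Y$ \textbf{thin} of dimension $D$ if it comes with an open subset $Y^\circ$ which is an oriented $D$-manifold, and $Y\setminus Y^\circ$ is a countable union of manifolds of dimension at most $D-2$.
By the countable sum theorem $Y\setminus Y^\circ$ has covering dimension at most $D-2$. Hence
\begin{equation}\label{eq:thin}
H^D_c(Y^\circ)\cong H^D_c(Y),
\end{equation}
and $\int_Y$ is defined on $H^D_c(Y)$.
Suppose instead that $Y$ is a thin cobordism of dimension $D+1$ between thin spaces $Y_0$ and $Y_1$. Then every class in $H^D_c(Y)$ comes from $H^D_c(Y^\circ)$, and by Stokes' theorem its integrals over $Y_0$ and $Y_1$ agree.

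\subsubsection*{Euler classes}
Let $s$ be a section of an oriented vector bundle $V$ over an oriented topological manifold $T$. Let $Y=s^{-1}(0)$, and let $\theta_V$ be the Thom class of $V$.
The \textbf{localized Euler class} $\eu(T,s)$ is the Borel--Moore class on $Y$ which is Poincar\'e dual to $s^*\theta_V\in H^*(T,T\setminus Y)$.
It commutes with restriction to open subsets, and it is the fundamental class of $Y$ wherever $s$ is smooth and transverse to zero.
If $s$ varies in a finite-dimensional family, its value on the continuation of a class is a fiber integral along $T$, and is therefore locally constant.

\subsection{Versal families and Thom classes}\label{subsec:thom}

Let $\fM$ be the stack of connected nodal curves of genus $g$ with $k$ marked points, not necessarily stable.

\begin{definition}
A \textbf{versal family} is a smooth quasi-projective variety $B$, possibly disconnected, with a projective family $\cC\to B$ of such curves whose classifying map $B\to\fM$ is smooth of constant relative dimension $r_B$.
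\end{definition}

For a marked curve $C$, the pairs consisting of a point $b\in B$ and an isomorphism $C\cong C_b$ form a complex manifold $F_B(C)$ of dimension $r_B$.
If $B_1$ and $B_2$ are versal families, then so is the scheme of isomorphisms $B_{12}=B_1\times_{\fM}B_2$. Its projections $f_1$, $f_2$ are holomorphic submersions, and the fiber of $f_1$ over $b$ is $F_{B_2}(C_b)$.

Let $M_B$ be the space of pairs $(b,u)$, where $u:C_b\to Q$ is a stable $J$-holomorphic map in class $A$. It is locally compact in the topology given by the Hausdorff distance between graphs in $\cC\times Q$.
Let $p_B:M_B\to\CM$ be the forgetful map.
The main example is the family $B_{m,N}$ of marked nodal curves of degree $m$ in $\PP^N$ with $H^1(\cO(1))=0$. For this family $F_B(C)=\Emb(C)$ and $M_B=U$.

We use the following standard properties of the Gromov topology, which also hold when $J$ varies in a path.
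\begin{enumerate}[label=(G\arabic*)]
\item\label{G1} The map $p_B$ is continuous and open, and $M_{B_{12}}\to M_{B_1}\times M_{B_2}$ is proper.
\item\label{G2} The space $\CM$ is compact, metrizable, and of finite covering dimension.
\end{enumerate}
In \ref{G1}, openness expresses versality, and properness is the uniqueness of Gromov limits.
For the dimension in \ref{G2}, recall that each of the finitely many strata is locally a finite quotient of a subset of the kernel of a linearized operator.
These kernels have bounded dimension. Indeed, along a convergent sequence in $M_B$, solutions of the linearized equation with supremum norm one have a uniformly convergent subsequence, by Gromov compactness in $TQ$.

By \ref{G1}, the fiber of $p_B$ over $(C,u)$ is $F_B(C)/\Aut(C,u)$.
Let $\tau$ be a class of degree $2r_B$, defined over an open subset of $\CM$ and with support proper over that subset. Then
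\begin{equation}\label{eq:fiber-integral}
(C,u)\longmapsto\int_{F_B(C)}\tau\qquad\text{is locally constant.}
\end{equation}
To see this, put $B_2=B$ and choose $B_1$ containing $C$. The pullback of this function by the open map $p_{B_1}$ is the degree zero class $f_{1!}f_2^*\tau$.
A \textbf{Thom class} for $B$ is a class $\tau\in H^{2r_B}_c(M_B)$ for which the function \eqref{eq:fiber-integral} is identically $1$.

\begin{theorem}[Existence of Thom classes]\label{thm:thom}
There is an integer $m$ such that $B_{m,N}$ has a Thom class for all sufficiently large $N$.
\end{theorem}

\begin{proof}
There are four steps.

\step{1}{We choose the degree.}
A multiple of a rational form close to $\omega$ has integral periods and tames $J$. Let $L\to Q$ be a complex line bundle whose Chern class it represents. Then $L$ has degree at least one on each nonconstant $J$-holomorphic curve.
For a stable map $u$ with marked points $z_1,\ldots,z_k$, consider the topological line bundle
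\[
L_u=\big(K_C(z_1+\cdots+z_k)\otimes u^*L^{3}\big)^{2g+1},
\]
where $K_C$ is the dualizing sheaf.
By stability, $L_u$ has degree at least $2g+1$ on each component. Its total degree $m$ does not depend on $u$.
Every holomorphic line bundle with the same degrees on the components is very ample and has vanishing $H^1$ (see \cite{CFHR}). It therefore has $h:=m+1-g$ independent sections.

Put $\ell=N+1-h$, and take $N$ so large that $2\ell\geq\dim\CM$ and $\ell\geq 1$.
Let $B\subset B_{m,N}$ be the open subset of \textbf{linearly normal} curves, those for which $\CC^{N+1}\to H^0(C,\cO(1))$ is onto.
It suffices to find a Thom class for $B$ and extend it by zero.

\step{2}{We construct a space $\widetilde U$ and a local homeomorphism $\widetilde U\to M_B$.}
Let $\widetilde U$ be the set of triples $(b,u,[\phi])$, where $(b,u)\in M_B$ and $[\phi]$ is a homotopy class of isomorphisms $\cO(1)|_{C_b}\to L_u$ of topological line bundles.
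Both line bundles are defined on the pullback of $\cC$ to $M_B$.
An isomorphism on one fiber extends to the nearby fibers, and extensions of homotopic isomorphisms are homotopic on all sufficiently close fibers.
This gives $\widetilde U$ a topology for which $\widetilde U\to M_B$ is a local homeomorphism.

Two distinct points over $(b,u)$ differ by a nonzero element of $H^1(C_b;\Z)$. This element remains nonzero on the nearby fibers, because collapsing vanishing cycles is surjective on $H_1$. Hence $\widetilde U$ is Hausdorff.

\step{3}{We compute the cohomology of the fibers of $\widetilde p:\widetilde U\to\CM$.}
The fiber over $(C,u)$ is $\widetilde F/\Aut(C,u)$, where $\widetilde F$ is the complex $r$-manifold of pairs $(\iota,[\phi])$ with $\iota\in F_B(C)$.
By the exponential sequence, the holomorphic line bundles on $C$ equipped with a homotopy class of isomorphisms to $L_u$ form an affine space over $H^1(C,\cO)$. This is the universal cover of a component of the Picard variety.
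By Step 1, the manifold $\widetilde F$ is a fiber bundle over this affine space, with fiber
\[
\{\text{linear surjections }\CC^{N+1}\to\CC^h\}/\CC^*.
\]
The space of surjections retracts to a Stiefel manifold, which is $2\ell$-connected. So $\widetilde F$ has the cohomology of $\CC P^\infty$ in degrees at most $2\ell$.

Let $c\in H^2(B)$ be the first Chern class of the vector bundle with fibers $H^0(C_b,\cO(1))$. On the displayed quotient this bundle is the sum of $h$ copies of the hyperplane bundle.
Thus $1,c,\ldots,c^\ell$ is a basis of $H^{\leq2\ell}(\widetilde F)$. In particular $\Aut(C,u)$ acts trivially on these groups.

\step{4}{We construct the class.}
The stalk of $R^i\widetilde p_!\R$ at $(C,u)$ is the invariant part of $H^i_c(\widetilde F)\cong H^{2r-i}(\widetilde F)^\vee$. It vanishes for $i>2r$.
Integration over $\widetilde F$ is a map of sheaves $R^{2r}\widetilde p_!\R\to\R$, as one sees by summing over the fibers of $\widetilde U\to M_B$ and applying \eqref{eq:fiber-integral}.
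Multiplication by $c^j$ followed by integration therefore defines a morphism
\[
\Phi:R\widetilde p_!\R\longrightarrow\bigoplus_{j=0}^{\ell}\R[2j-2r]
\]
in the derived category of sheaves on $\CM$.
By Step 3, it induces isomorphisms on the cohomology sheaves of degree at least $2r-2\ell$.
The cohomology sheaves of its cone lie in degrees less than $2r-2\ell$. Since $\dim\CM\leq2\ell$, the cone has no hypercohomology in degree $2r$.
As $\CM$ is compact, it follows that
\[
\Phi:H^{2r}_c(\widetilde U)\longrightarrow\bigoplus_{j=0}^{\ell}H^{2j}(\CM)
\]
is onto. Choose a preimage of $1\in H^0(\CM)$. Its sum over the fibers of $\widetilde U\to M_B$ is a Thom class.
\end{proof}

\subsection{Elementary transversality results}\label{subsec:transversality}

Fix a versal family $B$ and put $D=d+2r_B$. The total space $\cC$ is smooth.
Let $\cP$ be the space of pairs $(J',\nu)$, where $J'$ is a compatible almost complex structure on $Q$ and the \textbf{perturbation} $\nu$ is a smooth section of $\Hom_\R(T\cC,TQ)$ over $\cC\times Q$. We give $\cP$ the $C^\infty_{\mathrm{loc}}$ topology.
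Let $Z_B(J',\nu)$ be the space of pairs $(b,u)$ where $u:C_b\to Q$ represents $A$ and satisfies
\begin{equation}\label{eq:RT}
\big(du-\nu(\cdot,u)\big)^{0,1}=0
\end{equation}
with respect to $J'$ on each component. We again topologize by graphs. Then $M_B$ is open in $Z_B(J,0)$.

Near $M_B$, the union of these spaces is locally proper over $\cP$.
Indeed, the graph of a solution is pseudoholomorphic for the structure on $\cC\times Q$ obtained by conjugating $i\oplus J'$ with the shear $(w,v)\mapsto(w,v+\nu w)$. For small $\nu$ this structure is tame over a given compact subset of $\cC$.
Solutions which are uniformly close to a given one cannot bubble, since a bubble would be a nonconstant sphere in a small ball in $Q$. So the claim follows from Gromov compactness.

The curves with $\delta$ nodes form a submanifold of $B$ of complex codimension $\delta$. Over this submanifold, \eqref{eq:RT} is an ordinary Fredholm problem of index $D-2\delta$ for maps which match at the nodes.
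We call a solution \textbf{regular} if the linearization of this problem is onto.
Variations of $\nu$ produce every smooth $(0,1)$-form along $u$ which vanishes near the nodes, and these forms are dense in $L^p$.
The usual Sard--Smale argument \cite{RT,MS} therefore shows that for generic $\nu$ all solutions are regular, and that the same holds for the parametrized problem along a generic path.
This gives thin spaces of dimension $D$ and thin cobordisms between them. The open stratum consists of the solutions with smooth domain.

\begin{definition}
Let $\gamma\in H^D_c(M_B)$. Choose an open subset $\cY$ of the union of the spaces $Z_B(J',\nu)$ which is locally proper over $\cP$ and contains a support for $\gamma$. Continue $\gamma$ over a connected open neighborhood $\cP'$ of $(J,0)$.
Choose $x\in\cP'$ such that all points of $\cY_x$ are regular, and set
\[
\rho_B(\gamma):=\int_{\cY_x}\gamma_x.
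\]
We call $\rho_B$ the \textbf{Ruan--Tian class} of $M_B$.
\end{definition}

A generic path in $\cP'$ shows that this number does not depend on $x$. Taking $x$ generic and close to $(J,0)$, and using uniqueness of continuations, we see that it does not depend on the other choices.

\begin{lemma}\label{lem:RT}
The Ruan--Tian class has the following properties.
\begin{enumerate}
\item\label{RT1} On an open subset of $M_B$ consisting of regular solutions with smooth domain, $\rho_B$ is the fundamental class.
\item\label{RT2} If $\gamma_{J'}$ is the continuation of $\gamma$ to a nearby $J'$, then $\rho_B(\gamma_{J'})=\rho_B(\gamma)$.
\item\label{RT3} For the projections $f_i:M_{B_{12}}\to M_{B_i}$ we have $\rho_{B_{12}}=\rho_{B_i}\circ f_{i!}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (\ref{RT1}) we may take $x=(J,0)$. For (\ref{RT2}), a generic $x$ close to $(J',0)$ computes both sides.
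For (\ref{RT3}), pull back a small generic perturbation $\nu$ from $B_i$ to $B_{12}$. Its solution space is $Z_{B_i}(J,\nu)\times_{B_i}B_{12}$, which is regular because $f_i$ is a submersion on each stratum. Now apply Fubini's theorem on the open strata.
\end{proof}

The next lemma will be used only in \S~\ref{sec:compare}.
Let $V\to B$ be an oriented vector bundle of even rank, and let $\lambda$ be a smooth bundle map from its pullback to $\Hom_\R(T\cC,TQ)$.
Consider the space of triples $(b,u,v)$ with $v\in V_b$ and $(du-\lambda(v))^{0,1}=0$.

\begin{definition}
A \textbf{thickening} of an open set $Y\subset M_B$ is an open subset $T$ of this space with $T\cap\{v=0\}=Y$, such that:
\begin{itemize}
\item every point of $T$ is regular when $v$ is allowed to vary;
\item $T$ is a topological manifold, with an orientation which extends the usual one on the locus of smooth domains.
\end{itemize}
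We write $s_V$ for the section $(b,u,v)\mapsto v$.
\end{definition}

\begin{lemma}\label{lem:thickening}
If $T$ is a thickening of $Y$, then $\eu(T,s_V)$ is the restriction of $\rho_B$ to $Y$.
\end{lemma}

\begin{proof}
Let $\gamma\in H^D_c(Y)$. Choose a finite-dimensional space of sections of $V\to B$ which spans every fiber.
For $\sigma$ in this space, the zero set of $s_V-\sigma$ on $T$ is an open subset $Y_\sigma$ of $Z_B(J,\lambda(\sigma))$.
By Sard's theorem on each stratum of $T$, there are arbitrarily small $\sigma$ for which all points of $Y_\sigma$ are regular. For these $\sigma$,
\[
\pair{\gamma}{\eu(T,s_V)}=\pair{\gamma_\sigma}{\eu(T,s_V-\sigma)}=\int_{Y_\sigma}\gamma_\sigma=\rho_B(\gamma).
\]
The middle equality holds because, by \eqref{eq:thin}, the class $\gamma_\sigma$ comes from the open stratum, where the section is smooth and transverse to zero.
\end{proof}

\subsection{Solving the uniqueness problem}\label{subsec:solving}

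\begin{definition}
Choose a versal family $B$ with a Thom class $\tau$, and define
\begin{equation}\label{eq:vir}
\pair{\alpha}{[\CM]^{\vir}}:=\rho_B(\tau\cup p_B^*\alpha),\qquad\alpha\in H^d(\CM).
\end{equation}
\end{definition}

\begin{lemma}\label{lem:independent}
The number \eqref{eq:vir} does not depend on $B$ or $\tau$.
\end{lemma}

\begin{proof}
Given $(B_1,\tau_1)$ and $(B_2,\tau_2)$, consider $\gamma=f_1^*\tau_1\cup f_2^*\tau_2\cup p_{B_{12}}^*\alpha$. It has compact support by \ref{G1}.
Since $f_{1!}f_2^*\tau_2=1$, we have $f_{1!}\gamma=\tau_1\cup p_{B_1}^*\alpha$, and likewise for $f_2$.
By Lemma~\ref{lem:RT}(\ref{RT3}), both numbers equal $\rho_{B_{12}}(\gamma)$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:unique} and \ref{thm:count}]
We first check that $[\CM]^{\vir}$ satisfies the axioms. It is rational because the construction can be carried out over $\Q$.

\step{1}{Normalization.}
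The set $p_B^{-1}(\cM^*)$ consists of regular solutions with smooth domain. Simple maps have no nontrivial automorphisms, so $p_B$ is a submersion from this set onto $\cM^*$ with fibers $F_B(C)$.
The axiom follows from Lemma~\ref{lem:RT}(\ref{RT1}) and Fubini's theorem.

\step{2}{Deformation.}
Fix $t_0$, choose a Thom class $\tau$ for $J_{t_0}$, and let $\tau_t$ be its continuation.
By \eqref{eq:fiber-integral} and compactness, $\tau_t$ is a Thom class for $J_t$ when $t$ is close to $t_0$.
The classes $\tau_t\cup p_B^*\alpha$ are the continuation of $\tau\cup p_B^*\alpha$. By Lemma~\ref{lem:RT}(\ref{RT2}), the function $t\mapsto\pair{\alpha}{[\CM(J_t)]^{\vir}}$ is locally constant.

\step{3}{Stabilization.}
Let $B_2=B_{m,N}$, so that $U=M_{B_2}$. Let $B_1$ be a versal family with a Thom class $\tau_1$ for the moduli space $\CM'$.
The part of $M_{B_1}(Q\times\PP^N)$ lying over $U$ is the same space as $M_{B_{12}}(Q)$, and it has a Ruan--Tian class from each description.

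These two classes agree. Indeed, a perturbation $\nu$ for the pair $(B_1,Q)$ defines one for $(B_1,Q\times\PP^N)$, with zero component in $T\PP^N$, and one for $(B_{12},Q)$, by pullback. Near the space in question these have the same solutions. If $\nu$ is generic then both are regular, since $H^1(C,\iota^*T\PP^N)=0$. The orientations agree because the equation for $\iota$ is holomorphic.

Since $f_{2!}\tau_1=1$, Lemma~\ref{lem:RT}(\ref{RT3}) now gives, for all $\gamma\in H^{d+2r}_c(U)$,
\[
\pair{\gamma}{[\CM']^{\vir}}=\rho_{B_{12}}(\tau_1\cup f_2^*\gamma)=\rho_{B_2}(\gamma).
\]
For $\gamma=\tau\cup p^*\alpha$ the right side is $\pair{\alpha}{[\CM]^{\vir}}$.

\step{4}{Every system of virtual classes is given by the formula in Theorem~\ref{thm:count}.}
Choose $m$, $N$ and a Thom class $\tau$ by Theorem~\ref{thm:thom}, and put $\gamma=\tau\cup p^*\alpha\in H^{d+2r}_c(U)$.
Let $\cY$ be the space of pairs consisting of a compatible almost complex structure $J'$ on $Q\times\PP^N$ and a simple stable map in $\CM'(J')$.
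Being simple is an open condition, so $\cY$ is locally proper over the space of $J'$. Its fiber over $J\times i$ contains $U$.
Continue $\gamma$ over a connected open neighborhood of $J\times i$.

For generic $J'$, every stratum of $\cY_{J'}$ is regular. This is the classical argument of \cite[\S\S~3.2, 6.2]{MS}, which does not depend on the genus: an element of the cokernel of the universal linearization vanishes near an injective point on each component, and hence everywhere by unique continuation.
So $\cY_{J'}$ is thin with open stratum $\cM^*(J')$, and by \eqref{eq:thin} we may regard $\gamma_{J'}$ as a compactly supported class on $\cM^*(J')$.

Join $J\times i$ to such a $J'$ by a smooth path in the chosen neighborhood. The continuation of $\gamma$ extends by zero to the parametrized moduli space of this path.
For any system of virtual classes, the stabilization, deformation, and normalization axioms give in turn
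\[
\pair{\alpha}{[\CM]}=\pair{\gamma}{[\CM'(J\times i)]}=\pair{\gamma_{J'}}{[\CM'(J')]}=\int_{\cM^*(J')}\gamma_{J'}.
\]
The right side does not depend on the system, which proves uniqueness.
\end{proof}

\section{Comparing virtual fundamental classes}\label{sec:compare}

We take the foundational results of each theory as published, and recall below the statements that we use.

\subsection{The polyfold class}\label{subsec:polyfold}

By \cite[Thms.~1.7, 1.10, 1.11]{HWZGW}, the space $\CM$ is the zero set of an oriented $\ssc$-Fredholm section $\delbar$ of a strong bundle $\cW$ over a polyfold $\cZ$.
The isotropy groups act effectively, because $\dim Q>0$.

By a \textbf{linear family} we mean a parametrized $\ssc^+$-multisection $\Lambda_t$, with $t$ in a finite-dimensional vector space, whose local sections $s_i(x,t)$ are linear in $t$. We require that for small $t$ it is controlled by a pair which controls compactness; this can be arranged with a cutoff function equal to $1$ near $\CM$.
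The family is \textbf{transverse} at $y\in\CM$ if each map $(x,t)\mapsto\delbar x-s_i(x,t)$ has surjective linearization at $(y,0)$.
We use the following facts from \cite[Ch.~15]{HWZbook}; see also \cite[\S~3.3]{Sch1} and \cite{MW}.
\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} Linear families can be multiplied by cutoff functions and added, and a sum with independent parameters is transverse wherever one summand is. For each compact $K\subset\CM$ there is a linear family which is transverse along $K$ and supported in a prescribed neighborhood of $K$.
\item\label{P2} If $\Lambda$ is transverse along $\CM$, then the solutions $(x,t)$ with $t$ in a small ball form a weighted branched suborbifold $\cS$, proper over the ball. For almost all such $t$, the slice $\cS(t)$ is a compact oriented weighted branched suborbifold of dimension $d$.
\end{enumerate}

The $\ssc$-smooth functions separate points. Hence $\CM$ is the inverse limit of the compact sets $\phi(\CM)$, where $\phi$ runs over the $\ssc$-smooth maps from $\cZ$ to Euclidean spaces.
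By continuity of \v{C}ech cohomology, $H^*(\CM)$ is the direct limit over $\phi$ of the cohomology of germs of differential forms $\theta$ along $\phi(\CM)$.
For an open set $Y\subset\CM$, the germs which vanish near $\phi(\CM\setminus Y)$ compute $H^*_c(Y)$ in the same way.
If $\theta$ represents $\alpha\in H^d(\CM)$, we define
\[
\pair{\alpha}{[\CM]^{\poly}}:=\int_{\cS(t)}\phi^*\theta
\]
for small generic $t$. By Stokes' theorem \cite[Thm.~9.4]{HWZbook} this is independent of the choices; compare the \v{C}ech class of \cite{MW}.
Every de Rham class on $Q^k\times\CM_{g,k}$ is likewise pulled back from an open subset of a Euclidean space. So the invariants of \cite[Thm.~1.12]{HWZGW} are values of $[\CM]^{\poly}$, and Corollary~\ref{cor:gw} follows from Theorem~\ref{thm:compare}.

\begin{proof}[Proof of Theorem~\ref{thm:compare}, part \ref{part:poly}]
By Theorem~\ref{thm:unique} it suffices to verify the axioms. We use the same letter for a class and for a representing form $\phi^*\theta$.
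Suppose that the support of such a form meets the moduli space in a compact set $K$. Then, after shrinking the neighborhood of the moduli space on which the form is defined, its support lies in any prescribed neighborhood of $K$.

\step{1}{Normalization and deformation.}
Let the support of $\alpha$ meet $\CM$ in a compact subset $K$ of $\cM^*$. The section $\delbar$ is already transverse along $\cM^*$. By \ref{P1} there is a linear family which vanishes near $K$ and is transverse along $\CM$.
Near $K$, the space $\cS(t)$ is then $\cM^*$ with weight $1$ and its usual orientation. This proves normalization (compare \cite[\S~3]{Sch3}).

A path $J_t$ defines an oriented Fredholm section over $[0,1]\times\cZ$ with compact zero set \cite[\S~1.4]{HWZGW}. Represent the given class by a closed form near this zero set. A small generic perturbation gives a branched cobordism inside the domain of the form, and Stokes' theorem proves the deformation axiom.

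\step{2}{The forgetful map.}
Let $\cW'\to\cZ'$ and $\delbar'$ be the polyfold data for $Q\times\PP^N$.
There is an open set $\cZ'_0\subset\cZ'$ with $\cZ'_0\cap\CM'=U$ on which the first component is stable and the isotropy is trivial. We may assume that on $\cZ'_0$ every holomorphic second component lies in $\Emb(C)$.
Let $P:\cZ'_0\to\cZ$ forget the second component.

Fix $(u,\iota)\in U$ and choose good data at $u$, as in \cite[Ch.~3]{HWZGW}. These include stabilizing points $z$, and constraints $H_z\subset T_{u(z)}Q$ complementary to the image of $du(z)$.
If the disks in these data are small enough, the same choices on the domain give good data at $(u,\iota)$. We use the constraints $H_z\oplus T_{\iota(z)}\PP^N$, and product charts and metrics on the target.
Gluing and the exponential map act separately on the two factors.
So the uniformizer at $(u,\iota)$ consists of pairs $(x,\xi)$, where $x$ lies in the uniformizer at $u$ and $\xi$ is a section of $\iota^*T\PP^N$, and $P(x,\xi)=x$.
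In particular $P$ is $\ssc$-smooth. In these coordinates
\begin{equation}\label{eq:split}
\cW'=P^*\cW\oplus\cW'',\qquad\delbar'(x,\xi)=\big(\delbar x,\ \delbar''(x,\xi)\big).
\end{equation}
At a zero of $\delbar''$, the derivative of $\delbar''$ in $\xi$ is the Dolbeault operator of the pullback of $T\PP^N$. It is complex linear and onto.

\step{3}{Choice of perturbations.}
Let $\tau$ be a Thom class, and let $K\subset U$ be the intersection of its support with $\CM'$.
Choose open neighborhoods $\cV$, $\cV'$ of $K$ with $\overline{\cV}\subset\cV'$, and a cutoff function $\chi$ which equals $1$ on $\cV'$ and is supported in a small neighborhood of $K$ in $\cZ'_0$.
We may assume that the support of $\tau$ lies in a closed subset of $\cZ'$ contained in $\cV$, and that $P^*\alpha$ is defined on $\cV$. Then $\tau\wedge P^*\alpha$ represents $\tau\cup p^*\alpha$.

Let $\Lambda$ be a linear family on $\cZ$ which is transverse along $\CM$.
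We pull it back to a family with values in the summand $P^*\cW$; pullbacks of perturbations are studied in \cite{Sch2}.
By the triangular form of \eqref{eq:split}, the family $\chi\cdot P^*\Lambda$ is transverse along $\CM'\cap\cV'$.
Use \ref{P1} to add a family $\Lambda''_{t'}$ which vanishes on $\cV$ and is transverse along $\CM'\setminus\cV'$.
The sum is transverse along $\CM'$. Its solution sets $\cS'(t,t')$ satisfy
\[
\cS'(t,t')\cap\cV=\{(x,\iota)\in\cV\mid x\in\cS(t),\ \iota\text{ is holomorphic}\}.
\]

\step{4}{Stabilization.}
Over each local branch of $\cS$ or of $\cS(t)$, the pairs $(x,\iota)$ above form a manifold. By Step 2 it submerses to that branch, and the fibers are open subsets of the manifolds $\Emb(C)$. It has the same weight as the branch. Its orientation is the product of that of the branch and the complex orientation of the fiber.
If $G$ is the isotropy group of the uniformizer for $\cZ$, the space of pairs $(x,\iota)$ covers its image in $\cV$ with degree $\sharp G$. This accounts for the factor $1/\sharp G$ in the branched integral over $\cS(t)$.
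A partition of unity on $\cZ$ and Fubini's theorem now give, for small generic $(t,t')$,
\[
\int_{\cS'(t,t')}\tau\wedge P^*\alpha=\int_{\cS(t)}(P_!\tau)\,\alpha,
\]
where $P_!\tau$ is the integral of $\tau$ along the fibers.

The form $\tau$ is closed, and by \ref{P2} its support is proper over $\cS$. Hence $P_!\tau$ is locally constant on each local branch of $\cS$.
At $t=0$ it equals $1$, because $\tau$ is a Thom class. Since $\cS$ is proper over the ball, $P_!\tau=1$ on $\cS(t)$ for all small $t$.
This proves the stabilization axiom.
\end{proof}

\subsection{The class of a global Kuranishi chart}\label{subsec:kuranishi}

Fix $m$, and put $h=m+1-g$ and $G=U(h)$. Let $B_0\subset B_{m,h-1}$ be the versal family of linearly normal curves in $\PP^{h-1}$. The group $G$ acts on it.

\begin{definition}\label{def:framed}
A \textbf{framed global Kuranishi chart} for $\CM$ consists of:
\begin{itemize}
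\item a $G$-equivariant pair $(V,\lambda)$ over $B_0$, and a $G$-invariant thickening $T^{\pre}$ of an open subset of $M_{B_0}$;
\item a $G$-invariant open subset $T$ of a complex $G$-vector bundle over $T^{\pre}$, on which $G$ acts with finite stabilizers;
\item an oriented $G$-vector bundle $H\to T$ with an equivariant section $\sigma$.
\end{itemize}
We impose two conditions.
\begin{enumerate}
\item For the section $s=(s_V,\sigma)$ of $V\oplus H$, the forgetful map $s^{-1}(0)/G\to\CM$ is a homeomorphism.
\item\label{framed2} For a stable map $(C,u)$, let $F_u$ be the manifold of pairs consisting of $\iota\in F_{B_0}(C)$ and a point of $T$ over $(\iota(C),u\circ\iota^{-1},0)$. Then on $F_u$ the section $\sigma$ vanishes transversally along a single free $G$-orbit, and induces on it a fixed orientation of $G$.
\end{enumerate}
The class $[\CM]^{\Kur}$ is the localized Euler class of $s$ on $T/G$, where the fundamental class of $T/G$ is weighted as usual by the inverse order of the generic stabilizer.
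\end{definition}

\begin{remark}
Near their zero sets, the charts of \cite[\S~4]{AMS2} have this form.
There $V$ is a term of a finite-dimensional approximation scheme and $T^{\pre}$ is the pre-thickened moduli space.
A point of $T$ carries in addition a basis of the holomorphic sections of a line bundle determined by $u$.
The section $\sigma$ measures the failure of this basis to be unitary, and the difference between the embedding it defines and the given one.
Its zeros on $F_u$ are the unitary bases, which form one free orbit.
The orientation condition in (\ref{framed2}) says that the virtual tangent space has its usual orientation.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:compare}, part \ref{part:kur}]
Let $\St$ be the Stiefel manifold of isometric embeddings $\CC^h\to\CC^{N+1}$. For a $G$-space $X$, write $\widehat X=(X\times\St)/G$.
A linearly normal curve in $\PP^N$ spans a subspace of dimension $h-1$. Hence $B:=\widehat{B_0}$ is the versal family of linearly normal curves in $\PP^N$.
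The space $\widehat{T^{\pre}}$ is a thickening of an open set $Y\subset M_B$, with bundle $\widehat V$. The manifold $\widehat T$ is open in a vector bundle over it; let $f:\widehat T\to\widehat{T^{\pre}}$ be the projection.

The proper map $\widehat T\to T/G$ has as fibers the quotients of $\St$ by finite groups.
The manifold $\St$ is $2\ell$-connected, with $\ell=N+1-h$. By Poincar\'e duality it has no cohomology in the $2\ell$ degrees just below its dimension.
Take $2\ell\geq\dim T$. The Leray spectral sequence then provides a class $\kappa\in H^{\dim\St}(\widehat T)$ whose integral over each copy of $\St$ is $1$.

On $f^{-1}(Y)$ the section $\sigma$ has compact zero set. So we may define
\[
\tau:=f_!(\kappa\cup\sigma^*\theta_H)\in H^*_c(Y).
\]
Condition (\ref{framed2}) shows that $\tau$ is a Thom class for $B$, since
\[
\int_{F_B(C)}\tau=\int_{\widehat{F_u}}\kappa\cup\sigma^*\theta_H=\int_{(G\times\St)/G}\kappa=1.
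\]
For $\alpha\in H^d(\CM)$ we obtain
\begin{align*}
\pair{\alpha}{[\CM]^{\Kur}}
&=\pair{\alpha\cup\kappa}{\eu(\widehat T,s)}
=\pair{\alpha\cup\kappa\cup\sigma^*\theta_H}{\eu(\widehat T,s_V)}\\
&=\pair{\alpha\cup\tau}{\eu(\widehat{T^{\pre}},s_V)}
=\rho_B(\tau\cup p_B^*\alpha).
\end{align*}
The first and third equalities are Fubini's theorem, the second is $\theta_{V\oplus H}=\theta_V\cup\theta_H$, and the last is Lemma~\ref{lem:thickening}.
By Lemma~\ref{lem:independent} the result is $\pair{\alpha}{[\CM]^{\vir}}$.
\end{proof}

\subsection{The algebraic class}\label{subsec:algebraic}

Now let $Q$ be projective, and fix a versal family $B$ with a Thom class $\tau$.
Then $M_B$ is a quasi-projective scheme, smooth over the moduli stack of stable maps.
The obstruction theory of that stack relative to $\fM$ pulls back to one for $M_B$ relative to $B$. Its virtual class $[M_B]^{\alg}$ is the flat pullback of $[\CM]^{\alg}$ \cite[\S~7]{BF}.
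Applying Fubini's theorem over a dense open subset of each component of a representing cycle, we get
\[
\pair{\tau\cup p_B^*\alpha}{[M_B]^{\alg}}=\pair{\alpha}{[\CM]^{\alg}}.
\]
Part \ref{part:alg} of Theorem~\ref{thm:compare} is therefore a consequence of the following.

\begin{theorem}\label{thm:RT-alg}
If $Q$ is projective, then $\rho_B=[M_B]^{\alg}$.
\end{theorem}

Equality of two Borel--Moore classes is not a local question in general, but it is local in top degree. We therefore replace both classes by cones.

\subsubsection*{The algebraic cone}
For $y=(b,u)\in M_B$ put $\Ob_y=H^1(C_b,u^*TQ)$.
Choose a complex $E_0\to E_1$ of vector bundles on $M_B$ which represents the derived pushforward of $u^*TQ$ from the universal curve. Its cokernel at $y$ is $\Ob_y$.
The obstruction theory embeds the relative intrinsic normal cone $\mathfrak C$ in the stack $[E_1/E_0]$. The preimage of $\mathfrak C$ is an $E_0$-invariant cone $\fc\subset E_1$ of pure complex dimension $\dim B+\rank E_0$. By definition, $[M_B]^{\alg}$ is the intersection of the cycle $[\fc]$ with the zero section.

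An \textbf{obstruction bundle} over an open set $Y\subset M_B$ is an oriented topological vector bundle $V$ of even real rank, with linear surjections $q_y:V_y\to\Ob_y$ which locally lift to continuous bundle maps $V\to E_1$.
Local lifts can be patched by a partition of unity, and a lift defines a surjection $V\oplus E_0\to E_1$.
The preimage of $\fc$ has the form $\fc_V\oplus E_0$ for a closed subset $\fc_V\subset V$. Through the Thom isomorphisms, $[\fc]$ determines a Borel--Moore class $[\fc_V]$ of degree $D+\rank_\R V$.
The set $\fc_V$ depends only on $q$. So does its class, since the lifts form a convex set.
The following are immediate from the construction.
\begin{enumerate}[label=(C\arabic*)]
\item\label{C1} $\pair{\gamma\cup\theta_V}{[\fc_V]}=\pair{\gamma}{[M_B]^{\alg}}$ for $\gamma\in H^D_c(Y)$.
\item\label{C2} If $\psi:V'\to V$ is a surjection of oriented bundles of even rank, then $(V',q\circ\psi)$ is an obstruction bundle with $\fc_{V'}=\psi^{-1}(\fc_V)$ and $[\fc_{V'}]=\psi^*[\fc_V]$.
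\item\label{C3} Open subsets of $\fc_V$ have no compactly supported cohomology above degree $D+\rank_\R V$. By Mayer--Vietoris, Borel--Moore classes of that degree on $\fc_V$ are determined locally.
\end{enumerate}

\subsubsection*{The cone of a section}
Let $s:T\to V$ be a map from an oriented manifold to an oriented vector space, with zero set $Y$.
Let $\Gamma(s)$ be the closure of
\[
\{(x,s(x)/t,t)\mid x\in T,\ t>0\}\subset T\times V\times[0,\infty),
\]
and let $\fc(s)\subset Y\times V$ be its fiber over $t=0$.
The boundary of the fundamental class of $T\times(0,\infty)$ is a Borel--Moore class $[\fc(s)]$ on $\fc(s)$; we choose its sign so that it is homologous to the fibers over $t>0$. This construction is local on $Y$. Comparing $t=0$ with a small $t>0$ gives
\begin{equation}\label{eq:cone-euler}
\pair{\gamma\cup\theta_V}{[\fc(s)]}=\pair{\gamma}{\eu(T,s)}.
\end{equation}
If $T$ and $s$ are holomorphic, then $[\fc(s)]$ is the cycle of the normal cone of the analytic subspace $s^{-1}(0)$. Indeed, allowing complex $t$ gives the deformation to the normal cone \cite[Rem.~5.1.1]{Ful}, and the boundary of the locus where $t$ is real and positive is the divisor of $t$.

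\begin{proof}[Proof of Theorem~\ref{thm:RT-alg}]
In this proof $V$, $V'$, $V_0$ denote finite-dimensional complex vector spaces, with complex linear maps to the space of perturbations which vanish near the nodes. We regard them as trivial bundles.
Let $q_y:V\to\Ob_y$ send a perturbation to the Dolbeault class of its $(0,1)$-part along $u$.
Let $T_V$ be the space of triples $(b,u,v)$ which solve \eqref{eq:RT} with perturbation $v\in V$.
In the first three steps we work near a point $y_0=(b_0,u_0)$, and the perturbations need only be defined near $C_{b_0}$.

\step{1}{If $q_{y_0}$ is onto, then near $y_0$ the maps $q_y$ are onto, and $T_V$ is a smooth manifold and a thickening.}
Near $b_0$ the family $\cC$ is pulled back from the standard deformation of $C_{b_0}$ by plumbing and Beltrami differentials.
Thus $C_b$ is the union of a fixed compact bordered surface $\Sigma$, with Beltrami coefficient $\mu(b)$, and one neck
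\[
\{zw=t(b),\ |z|\leq1,\ |w|\leq1\}
\]
for each node of $C_{b_0}$. The functions $\mu$ and $t$ are holomorphic in $b$.
We may take the necks as small as we like, and we may require $\mu$ to vanish near $\partial\Sigma$ and near any given finite set.
We arrange that the perturbations vanish on the necks and that $u_0$ maps each neck into a holomorphic chart of $Q$.

A holomorphic map from a neck to $\CC^n$ is uniquely of the form $f_+(z)+f_-(w)$, where $f_\pm$ are holomorphic on the unit disk and $f_-(0)=0$.
So a point of $T_V$ consists of $b$, $v$, a map $u:\Sigma\to Q$, and functions $f_\pm$ for each neck. These must satisfy \eqref{eq:RT} on $\Sigma$ and the matching conditions
\[
u=f_+(z)+f_-(t/z)\ \text{ on }|z|=1,\qquad u=f_+(t/w)+f_-(w)\ \text{ on }|w|=1.
\]
Take $u$ and $f_\pm$ of Sobolev class $W^{3,2}$, and impose the matching conditions in $W^{5/2,2}$. The right sides are holomorphic in $(t,f_\pm)$ for small $t$, including $t=0$.
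Hence $T_V$ is the zero set of a smooth Fredholm section over a Banach manifold.

At $y\in M_B$, the derivative in $(u,f_\pm)$ is complex linear. By Mayer--Vietoris its kernel is $H^0(C_b,u^*TQ)$ and its cokernel is $\Ob_y$. The derivative in $v$ induces $-q_y$.
The implicit function theorem shows that $q_y$ is onto near $y_0$, and that $T_V$ is a manifold which submerses to $B$. It also shows that
\begin{equation}\label{eq:kernel}
\ker q_y=ds_V\big(\ker(T_yT_V\to T_bB)\big).
\end{equation}

The tangent space at $y_0$ is complex, and this orients $T_V$ near $y_0$.
At a nearby point with smooth domain, the derivative in $(u,f_\pm,v)$ differs from a complex linear operator by a small term of order zero supported in $\Sigma$. The linear homotopy between the two stays close to the operator at $y_0$, and so consists of surjections. Therefore this orientation is the usual one.

\step{2}{There is a space $V_0$ which is an obstruction bundle near $y_0$, and for which $\fc(s_{V_0})=\fc_{V_0}$ and $[\fc(s_{V_0})]=[\fc_{V_0}]$.}
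Choose finitely many smooth points of $C=C_{b_0}$ such that no nonzero holomorphic section of $K_C\otimes u_0^*T^*Q$ vanishes at all of them. Choose the model of Step 1 so that small disks around these points lie in $\Sigma$ and miss the support of $\mu$.
On each disk choose a centered coordinate $\zeta$ and a cutoff function $\chi$ equal to $1$ near the center.
Choose also vector fields $X_1,\ldots,X_n$ on $Q$ which form a holomorphic frame near the image of the disk.
Let $V_0$ be spanned by the perturbations $\zeta^{-1}\delbar\chi\otimes X_i$.
By Serre duality $q_{y_0}$ is onto.
The classes of these forms are the coboundaries of the principal parts $X_i/\zeta$. So $q$ comes from a map of coherent sheaves, and it lifts holomorphically to $E_1$.
Thus $V_0$ is an obstruction bundle, and $\fc_{V_0}$ is an analytic cone with a smooth surjection to $\mathfrak C$.

For $V_0$ the Fredholm section of Step 1 is holomorphic. Hence $T=T_{V_0}$ is a complex manifold and $s=s_{V_0}$ is holomorphic.
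The description of holomorphic maps in Step 1 is valid over any local Artin $\CC$-algebra. So the analytic subspace $s^{-1}(0)$ is $M_B$, with its scheme structure.
It follows that $\fc(s)$ is the normal cone of $M_B$ in $T$, which also has a smooth surjection to $\mathfrak C$.

We claim that, up to a universal sign, the composition $\fc(s)\to\mathfrak C\to[E_1/E_0]$ is given on points over $y$ by $q_y$.
Let $\cI\subset\fm\subset\cO_{T,y}$ be the ideal of $M_B$ and the maximal ideal.
A nonzero point of the normal cone over $y$ is a linear functional $\xi$ on $\cI$ which vanishes on $\fm\cI$. Its image in $V_0$ is $\xi(s)$.
For large $j$, the Artin--Rees lemma shows that $\xi$ identifies the kernel of
\[
R'=\cO_{T,y}/(\ker\xi+\fm^j)\longrightarrow R=\cO_{T,y}/(\cI+\fm^j)
\]
with $\CC$.
We have an $R$-point of $M_B$ and an $R'$-point of $B$. The intrinsic obstruction to lifting the former over the latter is the class of $\xi$.
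By \cite[Thm.~4.5 and \S\S~6--7]{BF}, its image in $\Ob_y$ is the usual obstruction to extending the map $u$ from the curve over $R$ to the curve over $R'$.
In Dolbeault cohomology, this obstruction is represented by $\delbar u'$ for any smooth extension $u'$.
The $R'$-point of $T$ is such an extension, and it satisfies $\delbar u'=\xi(s)$. This proves the claim.

The normal cone is invariant under $-1$, and under translation by the subspace \eqref{eq:kernel}. So the claim implies that $\fc(s)$ and $\fc_{V_0}$ are equal as sets.
It also implies that each irreducible component lies over the same component of $\mathfrak C$ for the two smooth surjections. Smooth maps preserve multiplicities, and hence the two cycles are equal.

\step{3}{Let $V'=V\oplus V''$, and suppose that $q_{y_0}|_V$ is onto. Then near $y_0$ there is a bundle surjection $\psi:V'\to V$ with $q\circ\psi=q$, such that $\fc(s_{V'})=\psi^{-1}\fc(s_V)$ and $[\fc(s_{V'})]=\psi^*[\fc(s_V)]$.}
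By Step 1, the projection $T_{V'}\to B\times V''$ is a submersion at $y_0$.
Choose local coordinates $T_{V'}\cong T_V\times V''$ which respect this projection and restrict to the identity on $T_V$. They preserve orientation, because the derivative of the projection at $y_0$ is complex linear.
By Hadamard's lemma,
\[
s_{V'}(x,w)=\big(s_V(x)-a(x,w)w,\ w\big)
\]
for a smooth function $a$ with values in $\Hom_\R(V'',V)$.
For $y\in M_B$ put $\psi_y(v,w)=v+a(y,0)w$.
Applying \eqref{eq:kernel} to $V'$, we find $q_y(-a(y,0)w,w)=0$. Hence $q\circ\psi=q$.

The formula
\[
\big((x,v,t),w\big)\longmapsto\big((x,tw),\ (v-a(x,tw)w,\ w),\ t\big)
\]
defines a homeomorphism between neighborhoods of $\{t=0\}$ in $\Gamma(s_V)\times V''$ and in $\Gamma(s_{V'})$. It preserves orientation where $t>0$.
At $t=0$ it maps $\fc(s_V)\times V''$ onto $\psi^{-1}\fc(s_V)$. This proves both assertions.

\step{4}{Conclusion.}
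Let $\gamma\in H^D_c(M_B)$ be supported in a relatively compact open set $Y$.
By Step 1 and compactness there is one space $V$, of globally defined perturbations, such that $q_y$ is onto for all $y\in Y$. A neighborhood $T$ of $Y$ in $T_V$ is then a thickening.

Near any point of $Y$, choose $V_0$ as in Step 2.
Apply Step 3 to $V_0\subset V\oplus V_0$. By \ref{C2}, the space $V\oplus V_0$ is an obstruction bundle, and its two cones agree together with their classes.
Restricting a lift shows that $V$ is an obstruction bundle as well.
Now apply Step 3 to $V\subset V\oplus V_0$. By \ref{C2} again, $\psi^{-1}\fc(s_V)=\psi^{-1}\fc_V$ and $\psi^*[\fc(s_V)]=\psi^*[\fc_V]$.
Since $\psi^*$ is a Thom isomorphism, $\fc(s_V)=\fc_V$ and $[\fc(s_V)]=[\fc_V]$ locally. By \ref{C3} this holds over all of $Y$.
Finally, Lemma~\ref{lem:thickening}, equation \eqref{eq:cone-euler}, and \ref{C1} give
\[
\rho_B(\gamma)=\pair{\gamma}{\eu(T,s_V)}=\pair{\gamma\cup\theta_V}{[\fc(s_V)]}=\pair{\gamma}{[M_B]^{\alg}}.\qedhere
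\]
\end{proof}

\end{document}
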